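\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\T{{\mathcal T}}
\def\M{{\mathcal M}}
\def\G{{\mathcal G}}
\def\K{{\mathcal K}}
\def\d{{\rm d}}
\def\p{\partial}
\def\e{\varepsilon}
\def\w{\omega}
\def\area{\operatorname{area}}
\def\vol{\operatorname{vol}_{WP}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}

\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\numberwithin{equation}{section}

\title[Willmore energy of conformal embeddings]
{Polynomial bounds for the Willmore energy of conformal embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\setcounter{section}{-1}

\begin{abstract}
Klein's problem of embedding a Riemann surface conformally in $\R^3$ is
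solved in a quantitative form. Let $w(X)$ be the infimum of the Willmore
energy over the conformal embeddings of a closed Riemann surface $X$ of genus
$g\ge2$. It is shown that
$$g^{11/10}\le w(X)\le g^{C},$$
where $C$ is an absolute constant, the upper bound holds for every $X$, and
the lower bound holds with Weil-Petersson probability tending to one as
$g\to\infty$. Branched conformal immersions need only linear energy, so in
most conformal classes the Willmore infimum is neither attained nor approached
by embeddings.
\end{abstract}
\maketitle

\section{Introduction}
Klein asked whether every closed Riemann surface is conformally equivalent to
a smooth surface embedded in $\R^3$. Garsia \cite{garsia} proved that it is,
and R\"uedy \cite{ruedy} extended the theorem to open surfaces. The usual
measure of how much a surface is bent is its Willmore energy $W=\int H^2$, and
we denote by $w(X)$ the infimum of $W$ over the smooth conformal embeddings of
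$X$. The minimization of $W$ in a conformal class has been studied in
\cite{schmidt,kl,ks,riviere}, among immersions which in general are allowed to
have branch points. Below the level $8\pi$ these are embedded by the theorem of
Li and Yau \cite{ly}. Above it little is known in higher genus; see the
discussion in \cite{ckpps}.

In particular, the size of $w(X)$ has remained unknown. Garsia's argument gives
no estimate, and to our knowledge it was not known that $w$ is bounded on the
moduli space $\M_g$. In the other direction, \cite{ly} gives
$w(X)\ge2\pi(g-1)\lambda_1(X)$, where $\lambda_1$ is the first eigenvalue of
the hyperbolic metric. By the work of Mirzakhani \cite{mirz} this is linear in
$g$ for most $X$. No argument that also applies to branched immersions can give
more, since a meromorphic function of degree at most $g+1$ is a branched
conformal immersion onto the round sphere, of energy at most $4\pi(g+1)$.

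Superlinear bounds are known for two related problems. Kolmogorov and Barzdin,
and later Gromov and Guth \cite{gg}, obtained them for the volume of thick
embeddings of expanders. Guth, Parlier and Young \cite{gpy} obtained one for
the length of a pants decomposition of a random surface, by comparing the
volume of $\M_g$ with that of the set of surfaces having a short decomposition.

In this paper we show that the cost of a conformal embedding is polynomial in
the genus, but is not linear: $w(X)\le g^C$ for all $X$, and
$w(X)\ge g^{11/10}$ for most $X$ (theorem \ref{main}). We do not determine the
exact exponent. The lower bound occupies sections 2--5. It is a comparison of
volumes of the kind used in \cite{gpy}, and its main point is that an embedded
surface of small energy consists mostly of parallel sheets, which can be joined
up in only a few ways. No lower bound on the distance between the sheets is
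assumed. The upper bound occupies sections 6 and 7. Like Garsia's proof it
consists of a deformation and a fixed point argument, both of which we make
uniform over $\M_g$.

\section{Surfaces and spines}
We fix the notation and collect the results that will be quoted. The letters
$c$ and $C$ denote positive constants independent of $X$ and $g$, which may
change from line to line. Hyperbolic length and area on $X$ are denoted by
$\ell$ and $m$, and $\T_g$ is the Teichm\"uller space. The {\it genus} of a
disconnected surface is the sum of the genera of its components. The genera of
disjoint subsurfaces of a surface add up to at most its genus.

\begin{fact}[\cite{st}]
\label{volume}
The Weil-Petersson volume of $\M_g$ is at least $c^gg^{2g}$.
\end{fact}

We call $X$ {\it expanding} if its hyperbolic diameter is at most $40\ln g$,
and $m(P)\le20\,\ell(\p P)$ for every subsurface $P$ with $m(P)\le m(X)/2$.

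\begin{fact}[\cite{mirz}, section 4]
\label{expanding}
The Weil-Petersson probability that $X\in\M_g$ is expanding tends to one as
$g\to\infty$.
\end{fact}

\begin{fact}[\cite{rt}, theorem A]
\label{diameter}
Let $\e$ be less than the Margulis constant. Two finite area hyperbolic
surfaces of genus $g$ with $p$ cusps, with no closed geodesics shorter than
$\e$, are at Teichm\"uller distance at most $C\ln((g+p)/\e)$ in the moduli
space.
\end{fact}

A {\it spine of genus $h\ge1$} is a connected graph embedded in an oriented
surface, whose regular neighborhood has genus $h$ and one boundary component.
We always delete dangling edges and forget bivalent vertices, so that it has at
most $6h-3$ edges. Its {\it type} is its isomorphism class as a ribbon graph.
Every connected ribbon graph of genus $h\ge1$ contains a spine of genus $h$:
keep deleting edges which have different faces on their two sides.

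\begin{fact}[\cite{wl}, \cite{tutte}]
\label{maps}
There are at most $(Ch^2)^h$ rooted types of spines of genus $h$, and at most
$C^n$ rooted planar maps with at most $n$ edges.
\end{fact}

An expanding surface has a spine $G_0$ of genus $g$ with
\begin{equation}
\label{G0}
\ell(G_0)\le Cg\ln g.
\end{equation}
Indeed, choose a spanning tree in the cut locus of a point. Each of the $2g$
remaining edges of the cut locus is crossed by a loop made of two minimizing
geodesics from that point, and these loops cut $X$ into a disc.

When $X$ is conformally embedded in $\R^3$ we identify it with its image, and
write $\d s$, $\d a$ and $\area$ for the Euclidean quantities. Conformality
means that the hyperbolic length and area elements are $\varrho\,\d s$ and
$\varrho^2\d a$ for some function $\varrho$. Let $A$ be the second fundamental
form, and regard $\mu=|A|^2\d a$ as a measure on $\R^3$. With $H$ the average
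of the principal curvatures, the Gauss-Bonnet theorem gives
\begin{equation}
\label{total}
\mu(\R^3)=4W+8\pi(g-1).
\end{equation}

\section{Volume estimate}
We will bound the volume of a subset of $\M_g$ by counting ribbon graphs and
estimating the contribution of each, as is done for punctured surfaces in
\cite{penner} and \cite{grushevsky}. The estimate for one graph that we need is
theorem \ref{onegraph}. Let $G$ be a spine of genus $g$ in a closed surface $S$
of genus $g\ge2$, and put $d=6g-6$.

A {\it multicurve} is an isotopy class of disjoint unions of noncontractible
simple closed curves, parallel components being allowed. Let $i(\alpha)$ be the
least number of crossings with $G$ of a representative of $\alpha$ that is
transverse to the edges and avoids the vertices. A representative of $k\alpha$
splits into $k$ representatives of $\alpha$, so $i(k\alpha)=k\,i(\alpha)$. For
measured foliations, train tracks and the Thurston measure we refer to
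\cite{ph}.

\begin{lm}
\label{tracks}
For every $\Lambda>0$ there is a compact set $\K$ of measured foliations, of
Thurston measure at most $C^g\Lambda^d/d!$, which contains $\alpha/t$ whenever
$i(\alpha)\le t\Lambda$.
\end{lm}
\begin{proof}
Cutting along $G$ gives a polygon with fewer than $12g$ sides. A representative
of $\alpha$ with $i(\alpha)$ crossings meets it in $i(\alpha)$ arcs, each
joining two different sides. Collapse the arcs joining the same pair of sides
to one branch. This gives a weighted track $\tau$, with one switch on each edge
of $G$ that is crossed, and with total weight $i(\alpha)$. The branches are
noncrossing chords of the polygon, so at most $C^g$ tracks arise in this way.

Among the minimal representatives of all multiples of $\alpha$ choose one whose
track has the fewest branches, and double it so that its weight vector $u$ is
even. We claim that every complementary region of $\tau$ has negative index. A
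disc without cusps would be bounded by a contractible component. If there were
a disc with one cusp, we could pull the strand surrounding it across the disc
and past the switch, and lower the number of crossings.

Suppose a region is a disc with two cusps or an annulus without cusps. Let
$v_1$ and $v_2$ count how many times its two sides run along each branch, and
put $v=v_2-v_1$. Pushing a strand across the region shows that $u+v$ and $u-v$
represent the same multicurve as $u$. By minimality the entries of $v$ add up
to zero. If $v=0$, each branch adjacent to the region has the region on both
sides. Going around the switches, we see that the closure of the region is then
all of $S$, and so $\chi(S)=0$, which is false. Thus $v$ has a negative entry.
Its entries lie in $\{0,\pm1,\pm2\}$ and $u$ is even, so we can repeat the push
until some weight is exactly zero. This contradicts the choice of $\tau$, and
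proves the claim.

Let $\K$ consist of the foliations carried with total weight at most $\Lambda$
by one of our tracks all of whose regions have negative index. We have shown
that $\K$ contains the required points. The cone of weights on such a track
embeds in the space of measured foliations, so it has dimension at most $d$,
and some $d$ or fewer of the weights determine the rest. There are therefore at
most $\binom{N+d}{d}$ integer weight systems of total weight at most $N$. The
Thurston measure is the scaling limit of the count of integer points, and the
bound follows.
\end{proof}

\begin{thm}
\label{onegraph}
Let $U\subset\T_g$ be the set of surfaces on which $G$ is isotopic to a graph
of length less than $\Lambda$. Then $\vol(U)\le(C\Lambda/g)^{6g-6}$.
\end{thm}
\begin{proof}
Fix a pants decomposition of $S$. For $X\in\T_g$ let $F(X)$ be its
orthogeodesic foliation (see \cite{cf}). Each pair of pants is foliated by the
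shortest segments to its boundary, joined up along the cut locus, and the
transverse measure is arclength on the boundary. The projection to a geodesic
does not increase length, so the transverse measure of a path is at most its
length.

The foliation $F(X)$ meets each pants curve with measure equal to its length,
and a Fenchel-Nielsen twist changes the corresponding Dehn-Thurston twist by
the same amount. In these two systems of coordinates $F$ thus has the form
$(l,\theta)\mapsto(l,\theta+\theta_0(l))$ with $\theta_0$ continuous. It is a
homeomorphism onto an open set. By Wolpert's formula \cite{wolpert} it takes
the Weil-Petersson volume to the Thurston measure, up to a normalizing factor
between $C^{-g}$ and $C^g$.

Suppose $X\in U$ and $tF(X)$ is a multicurve $\alpha$. Choose closed leaves of
$F(X)$ at spacing $1/t$, with a random offset. They represent $\alpha$, and the
expected number of their crossings with the short copy of $G$ is less than
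$t\Lambda$. Hence $F(X)\in\K$. Such $X$ are dense in the open set $U$, so
$F(U)\subset\K$, and lemma \ref{tracks} gives the theorem.
\end{proof}

\section{Gauss-Bonnet theorem}
In this section and the next two, $X$ is conformally embedded in $\R^3$ and $g$
is large. For an open ball $B$ let $tB$ be the concentric ball $t$ times as
large, and let $h(B)$ be the genus of $X\cap B$. A ball in which there is no
curvature can still be crossed by any number of flat sheets. To ignore them,
let $X_B$ be the union of those components of $X\cap B$ that contain a loop not
contractible in $X$.

\begin{lm}
\label{density}
If $B$ has radius $r$, then $\area(X_B)\le14r^2\mu(2B)$.
\end{lm}
\begin{proof}
Let $B$ be centered at the origin, and write $B_\rho=\{|x|<\rho\}$. Choose a
regular value $\rho\in(r,2r)$ of $|x|$ on $X$ at which the derivative of
$\mu(B_\rho)$ is at most $\mu(2B)/r$. Let $P$ be the closure of $X_{B_\rho}$,
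and let $x^T$ be the tangential part of $x$. By the coarea formula
$$\rho^2\int_{\p P}\frac{|A|^2}{|x^T|}\,\d s\le2\mu(2B).$$
If $T$ is the unit tangent of $\p P$, its geodesic curvature is
$$\frac{1+\langle x,A(T,T)\rangle}{|x^T|}\ge\frac{1-\rho|A|}{|x^T|}
\ge\frac{1-\rho^2|A|^2}{2|x^T|}.$$
No component of $P$ is a disc, and the Gauss curvature is at least $-|A|^2/2$.
By the Gauss-Bonnet theorem the integral of the geodesic curvature is thus at
most $\mu(2B)/2$. Therefore $\int_{\p P}\d s/|x^T|\le3\mu(2B)$, and $\p P$ has
Euclidean length at most $3\rho\,\mu(2B)$. Integrating
$\Delta|x|^2/2=2+\langle x,\operatorname{tr}A\rangle$ over $P$ we get
$$2\area(P)\le3\rho^2\mu(2B)+\int_P\sqrt2\,\rho|A|\,\d a
\le\tfrac72\rho^2\mu(2B)+\area(P).$$
Since $X_B\subset P$ and $\rho<2r$, the lemma follows.
\end{proof}

\begin{lm}
\label{genus}
A compact subsurface $P\subset X$ of genus $h$ satisfies
$2\pi h\le m(P)+\ell(\p P)$.
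\end{lm}
\begin{proof}
We may assume that $P$ is connected, that $h\ge1$ and that $P\ne X$. The
hyperbolic area of a disc is less than its perimeter, so we may also fill in
the contractible boundary curves. Then $P$ lifts to the cover of $X$ with group
$\pi_1(P)$, and its complement there consists of one annulus for each boundary
curve $\gamma$. The convex core of the cover has area
$2\pi|\chi(P)|\ge2\pi h$.

Lift the annulus further to the cyclic cover associated with $\gamma$. Let $u$
be the signed distance from the closed geodesic, positive on the side of the
core. The field $\tanh u\,\nabla u$ has divergence one and norm less than one,
and vanishes where $u=0$. So the part of the annulus lying in the core has area
at most $\ell(\gamma)$.
\end{proof}

An embedded surface can have its topology spread over very many scales. For
expanding surfaces this is limited by the next proposition. Put
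$\delta=1/\ln g$, and let $R>0$ be the infimum of the radii of the balls $B$
for which $X\setminus\overline B$ has genus less than $\delta g$. Define
$$\Phi(B)=m(X_B)+h(B).$$
This quantity increases with $B$ and is at most $14g$.

\begin{prop}
\label{growth}
Let $X$ be expanding, and let $B$ be a ball of radius $r\le R/2$ with
$h(B)\ge1$. Then
$$\Phi(2B)-\Phi(B)\ge c\,\delta^2\,\frac{\Phi(B)^2}{\mu(4B)}.$$
\end{prop}
\begin{proof}
For a regular value $\rho\in(r,2r)$ let $P$ be the closure of $X_{B_\rho}$, let
$P'$ be the closure of its complement, and let $\ell(\rho)$ be the hyperbolic
length of their common boundary. If $m(P)\le m(P')$, then
$m(P)\le20\ell(\rho)$, and lemma \ref{genus} gives $\Phi(B)\le C\ell(\rho)$.
Otherwise we apply the same argument to $P'$, which has genus at least
$\delta g$ since $\rho<R$, and get $\delta g\le C\ell(\rho)$. In both cases
$\ell(\rho)\ge c\delta\Phi(B)$. By the coarea formula and the Cauchy-Schwarz
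inequality
$$c\,r\delta\Phi(B)\le\int_{X_{2B}\setminus X_B}\varrho\,\d a
\le\area(X_{2B})^{1/2}\bigl(m(X_{2B})-m(X_B)\bigr)^{1/2}.$$
It remains to apply lemma \ref{density} to $2B$.
\end{proof}

\section{Plane sections}
Here we use that $X$ is embedded. A plane section of $X$ consists of disjoint
curves, and we show that few of them are innermost. The first lemma is a
version for arcs, without the sharp constant, of the inequality between area
and elastic energy of \cite{bh,fkn}.

\begin{lm}
\label{finger}
Let a smooth plane arc $\gamma$, of curvature $\kappa$, and the segment $I$
joining its ends bound a Jordan domain $\Omega$. Put
$e=\int_\gamma\kappa^2\d s$, and suppose that at one end the tangent line of
$\gamma$ makes an angle at least $\varphi\in(0,1]$ with the line of $I$. Then
$$|I|\ge c\varphi^2/e\quad\text{or}\quad\area(\Omega)\ge c/e^2.$$
\end{lm}
\begin{proof}
Put $r=1/(400e)$. By the Cauchy-Schwarz inequality the tangent turns by at most
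$1/10$ along any subarc of length at most $4r$. If $\gamma$ has length
$L\le4r$, then $L\le2|I|$. The tangent is somewhere parallel to $I$, and so
$\varphi^2\le Le\le2|I|e$. Thus we may assume that $L>4r$ and $|I|\le r/10$.

Call a segment a {\it shortcut} if it has length at most $r/10$, joins two
points that are more than $4r$ apart along $\gamma$, and either equals $I$ or
has its interior in $\Omega$. Choose a shortcut $ab$ for which the length of
the subarc $\gamma_{ab}$ is within $r/2$ of the infimum. Let
$\Omega'\subset\Omega$ be the domain bounded by $ab$ and $\gamma_{ab}$. Let
$\gamma'$ be the part of $\gamma_{ab}$ at arclength between $r$ and $2r$ from
$a$, and let $n$ be the inner unit normal at one of its points.

For $x\in\gamma'$ the segment from $x$ to $x+rn/10$ starts into $\Omega'$. It
does not meet $ab$, because $|x-a|\ge0.9r$. Suppose it first meets
$\gamma_{ab}$ again at $y$. The segment is almost normal to $\gamma$ at $x$, so
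$y$ is more than $4r$ away from $x$ along $\gamma$, and in particular lies
between $x$ and $b$. Then $xy$ is a shortcut whose subarc is shorter than
$\gamma_{ab}$ by at least $r$, which is impossible. So all these parallel
segments lie in $\overline\Omega$, and they sweep out an area of at least
$r^2/20$.
\end{proof}

Let $B$ be a ball of radius $r$. Consider a cubical grid of mesh $r/4$, with
uniformly random orientation and offset. Almost surely $X$ is transverse to its
planes and lines and misses its vertices. A {\it wall} is a closed square of
the grid contained in $B$. The surface $X_B$ meets a wall in disjoint arcs and
circles. We call an arc a {\it cap} if its ends are consecutive points of $X_B$
on one side of the wall. Let $n_B$ be the number of points of $X_B$ on the
lines of the grid, let $\ell_B$ be the hyperbolic length of the intersection of
$X_B$ with the walls, and let $k_B$ be the number of caps.

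\begin{prop}
\label{sections}
With $\mu_B=1+\mu(2B)$, the expected values satisfy
$$\E\,n_B\le C\mu_B,\qquad\E\,\ell_B\le C\sqrt{\mu_B\,m(X_B)},\qquad
\E\,k_B\le C\mu_B^{2/3}.$$
\end{prop}
\begin{proof}
Rescale so that $r=1$. Then $\area(X_B)\le14\mu_B$ by lemma \ref{density}. The
Crofton formulas give $\E\,n_B\le C\area(X_B)$ and
$\E\,\ell_B\le C\int_{X_B}\varrho\,\d a$, and the first two bounds follow.

Let $n_\varphi$ be the number of points at which a line of the grid crosses
$X_B$ at an angle less than $\varphi$. At a given point of $X_B$ the directions
making such an angle have probability at most $\varphi$, and projection along
them multiplies the area element by at most $\varphi$. Hence
$\E\,n_\varphi\le C\varphi^2\mu_B$.

Let $e$ be the integral of $\kappa^2\d s$ over the sections of $X_B$ by the
walls. A plane meeting $X$ at an angle $\theta$ cuts out a curve with
$|\kappa|\le|A|/\sin\theta$. By the coarea formula the integral of
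$\int\kappa^2\d s$ over all planes of a given direction is at most
$\int_{X_B}|A|^2\d a/\sin\theta$. The mean of $1/\sin\theta$ over all
directions is $\pi/2$, so $\E\,e\le C\mu_B$.

There is a bounded number of walls, and the caps in one wall cut off disjoint
domains $\Omega_i$ and disjoint segments $I_i$. Let $e_i$ be the integrals of
$\kappa^2\d s$ over the caps. By lemma \ref{finger}, for all but $Cn_\varphi$
caps
$$c\le\varphi^{-1}|I_i|^{1/2}e_i^{1/2}+\area(\Omega_i)^{1/3}e_i^{2/3}.$$
Summing and using H\"older's inequality we get
$k_B\le C(n_\varphi+\varphi^{-1}e^{1/2}+e^{2/3})$. Now take
$\varphi=\mu_B^{-1/6}$ and apply Jensen's inequality.
\end{proof}

\section{Cube combinatorics}
Throughout this section we assume that
\begin{equation}
\label{hyp}
X\text{ is expanding}\qquad\text{and}\qquad\mu(\R^3)\le E:=5g^{11/10}.
\end{equation}
We will cut $X$ along the boundaries of a nested family of cubes, and read off
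from the pieces a short spine which has few possible types. The terms $o(1)$
depend only on $g$. Put $\beta=13/25$ and $\Theta=E/(\delta g)$. Fix a ball
$B_*$ of radius at most $2R$ such that $X\setminus\overline B_*$ has genus less
than $\delta g$.

\begin{df}
For $j\ge0$ let $t_j=100R\cdot2^{-j}$. The {\it balls of level $j$} are the
balls of radius $2t_j$ centered at the points of $t_j\Z^3$. Such a ball is
{\it active} if
$$h(B)\ge g^\beta\qquad\text{and}\qquad\mu(20B)\le\Theta\,h(60B).$$
We also declare active the balls of level $0$ that meet $B_*$.
\end{df}

Every closed cube of side $t_j$, in any position, lies in a ball of level $j$.
There are finitely many active balls, since $h(B)=0$ for all small $B$.

\begin{lm}
\label{overlap}
No point lies in more than $D=Cg^{1/10}\ln^4g$ of the balls $2B$ with $B$
active. The number $N$ of active balls is at most $CDg^{1-\beta}$.
\end{lm}
\begin{proof}
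Fix a point $y$, and let $B_s$ be the ball of radius $s$ about it. Each level
contributes a bounded number of balls with $y\in2B$, and only a bounded number
of levels have radius greater than $R/8$. Suppose $y\in2B$, where $B$ is active
and has radius $r\le R/8$. Then $B\subset B_{4r}$, $B_{16r}\subset20B$ and
$60B\subset B_{64r}$, so that
$$h(B_{4r})\ge1\qquad\text{and}\qquad\mu(B_{16r})\le\Theta\,h(B_{64r}).$$
Since $h$ is monotone and at most $g$, we have $h(B_{64r})\le2h(B_{4r})$ for
all but $C\ln g$ of these levels. For the others proposition \ref{growth} gives
$\Phi(B_{8r})\ge(1+c\delta^2/\Theta)\,\Phi(B_{4r})$. As $\Phi$ stays between
$1$ and $14g$, this happens at most $C\Theta\delta^{-2}\ln g$ times, which
proves the first statement.

If $B'$ meets $B$ and is at least as large, then $2B'$ contains the center of
$B$. Going through the active balls in order of decreasing radius, we can
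therefore divide them into at most $D$ families of disjoint balls. In each
family the numbers $h(B)$ add up to at most $g$, and the bound for $N$ follows.
\end{proof}

Summing over the active balls we thus have
$$\sum\mu_B\le g^{6/5+o(1)},\qquad\sum m(X_B)\le g^{11/10+o(1)},\qquad
N\le g^{29/50+o(1)}.$$
Take a random grid of mesh $t_0$ together with its dyadic subdivisions, and
apply proposition \ref{sections} to each active ball of level $j$ and the grid
of mesh $t_{j+1}$. With probability at least $0.88$ the closure of $B_*$ lies
inside a cube $Q_*$ of the coarsest grid. By the inequalities of H\"older and
Markov we can fix a grid with this property, transverse to $X$, for which
\begin{equation}
\label{sums}
\sum n_B\le g^2,\qquad\sum\ell_B\le g^{23/20+o(1)},\qquad
\sum k_B\le g^{149/150+o(1)}.
\end{equation}
The last exponent is $\frac23\cdot\frac65+\frac13\cdot\frac{29}{50}$, and what
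matters is that it is less than one.

Now we subdivide, starting from $Q_*$. Given a cube $Q$ of side $t_j$, choose a
ball $B(Q)$ of level $j$ containing it. If $B(Q)$ is active, cut $Q$ into eight
cubes and treat them in the same way. Otherwise call $Q$ {\it terminal}. The
process is finite, and each ball serves for a bounded number of cubes. For a
subdivided cube $Q$ let $\Gamma_Q$ be the intersection of $X_{B(Q)}$ with the
$36$ faces of its eight parts. This is a graph, whose vertices are the points
on the lines of the grid, together with some circles.

Move the faces of each cube of side $t_j$ inwards by $(j+1)\e$, with $\e$ very
small. The boundaries of the cubes become disjoint. They divide $\R^3$ into the
exterior of $Q_*$, the terminal cubes, and a thin {\it shell} for each
subdivided cube. They cut $X$ along disjoint simple closed curves into
connected {\it pieces}. Each curve is close to a section of the boundary of an
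original cube, so those curves that are not contractible in $X$ have total
length at most $C\sum\ell_B$. By transversality, a piece of positive genus in
the shell of $Q$ is a ribbon neighborhood of a slightly displaced component of
$\Gamma_Q$.

\begin{df}
A piece of positive genus is {\it small} if its genus is less than $g^\beta$.
Otherwise it is {\it large} if it lies in a shell, and {\it exceptional} if it
does not.
\end{df}

\begin{lm}
\label{exceptional}
The exceptional pieces have total genus at most $2\delta g$.
\end{lm}
\begin{proof}
Those outside $Q_*$ have total genus less than $\delta g$. Any other lies in a
terminal cube $Q$ whose ball $B=B(Q)$ has $h(B)\ge g^\beta$, and so
$\mu(20B)>\Theta\,h(60B)$. By the Vitali covering lemma we can choose balls
$B_i$ among these so that the $20B_i$ are disjoint and each of the cubes lies
in some $60B_i$. The total genus is then at most
$\sum h(60B_i)\le E/\Theta=\delta g$.
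\end{proof}

\begin{lm}
\label{patterns}
The ordered list of the rooted ribbon graphs corresponding to the large pieces,
taken in any order and with any roots, belongs to a set of size $e^{o(g)}$
which depends only on $g$.
\end{lm}
\begin{proof}
The arcs of $\Gamma_Q$ in one face define a noncrossing matching of points on
its boundary. Starting from a corner, write this matching as a word in
parentheses. The number of runs of equal symbols is twice the number of
occurrences of ``$()$'', and all but three of these occurrences are caps.
Record the lengths of the runs and the number of points on each side, for each
of the $36$ faces. This is a list of at most $C(1+k_{B(Q)})$ integers, none
greater than $g^2$.

The list determines the graph $\Gamma_Q$, apart from its circles. It also
determines the ribbon structure of each component up to orientation: the cyclic
order at a vertex is that of the faces around the line, and the band along an
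arc is the product of the arc with the direction normal to its face. By
(\ref{sums}) the lists of all the cubes together have at most
$g^{149/150+o(1)}$ entries, so there are $e^{o(g)}$ possibilities for them.
There are at most $g^{1-\beta}$ large pieces, and for each of them at most
$g^C$ choices of a cube, a component, an orientation and a root.
\end{proof}

\begin{thm}
\label{fewspines}
There is a set $\G$ of types of spines of genus $g$, depending only on $g$,
with $|\G|\le C^gg^{2\beta g}$, such that every conformally embedded $X$
satisfying (\ref{hyp}) has a spine of a type in $\G$ and of hyperbolic length
at most $g^{23/20+o(1)}$.
\end{thm}
\begin{proof}
Let $P_1,\dots,P_p$ be the pieces of positive genus, and let $h_i$ be their
genera. In the graph dual to the cutting curves choose a spanning tree, and let
$\gamma_1,\dots,\gamma_k$ be the curves not in it. They are nonseparating, and
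$k+\sum h_i=g$.

We choose a spine $G_i$ of genus $h_i$ for each $P_i$. If $P_i$ is large, we
take $G_i$ inside the displaced component of $\Gamma_Q$, by a fixed rule
depending only on the rooted ribbon graph. Otherwise add to $P_i$ the discs
bounded by its contractible boundary curves, and call the result
$\widehat P_i$. These discs contain neither a piece of positive genus nor a
curve $\gamma_j$, and the $\widehat P_i$ have disjoint interiors. Put the spine
$G_0$ of (\ref{G0}) in general position. It meets every boundary curve of
$\widehat P_i$, so the graph $(G_0\cap\widehat P_i)\cup\p\widehat P_i$ cuts
$\widehat P_i$ into discs. We take $G_i$ in this graph and push it slightly
into the interior.

The $G_i$ and $\gamma_j$ are disjoint, and their complement is a sphere with
$p+2k$ holes. Their union with $G_0$, again in general position, is a connected
graph all of whose faces are discs. As long as there are two faces, some edge
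of this graph lying in $G_0$ has different faces on its sides, and we delete
it. We end with a spine $G$ of genus $g$ containing all the $G_i$ and
$\gamma_j$, and
$$\ell(G)\le C\ell(G_0)+C\sum\ell_B\le g^{23/20+o(1)}.$$

It remains to count the types of $G$. Cut $X$ along the $G_i$ and $\gamma_j$
and fill the holes with discs. Then $G$ becomes a planar map with at most $12g$
edges. We root it, and record which faces are holes, whether each hole comes
from a curve or from a small, large or exceptional piece, and the numbers
$h_i$. We also mark the corners that come from the vertices of the $G_i$, and
one base corner in each hole. By fact \ref{maps} there are at most $C^g$
possibilities for all this. To recover $G$ we only need in addition the pairing
of the $2k$ holes that come from curves, and the rooted type of each $G_i$.

There are at most $(2g)^k$ pairings. By fact \ref{maps} a small piece allows at
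most $(Cg^{2\beta})^{h_i}$ rooted types. The exceptional pieces together allow
at most $(Cg^2)^{2\delta g}\le C^g$ by lemma \ref{exceptional}, and the large
pieces $e^{o(g)}$ by lemma \ref{patterns}. Since $2\beta>1$ and
$k+\sum h_i=g$, the product is at most $C^gg^{2\beta g}$.
\end{proof}

\section{Model embedding}
We turn to the upper bound, so $X$ is now an arbitrary surface of genus
$g\ge2$. In this section we embed it with polynomially bounded distortion, and
conformally on its thin part. Fix an integer $k\ge2$, to be specified in the
next section, and then a small $\e_0>0$ depending on $k$. Constants may depend
on both.

By the collar lemma the closed geodesics of length $l<\e_0$ lie in disjoint
cylinders
$$z=x+iy,\qquad x\in\R/\Z,\qquad 2/3\le y\le\pi/l-2/3,$$
with metric $l^2|\d z|^2/\sin^2(ly)$. We call the part $3\le y\le\pi/l-3$ a
{\it neck}. Let $\sigma$ be the conformal metric equal to $4\pi^2|\d z|^2$ for
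$2\le y\le\pi/l-2$, equal to the hyperbolic metric outside the sets
$1\le y\le\pi/l-1$, and interpolated by a fixed cutoff. Its curvature is
bounded with all derivatives, independently of $\e_0$, and its injectivity
radius is at least $c$. From now on $\nabla$, the distance $d(\cdot,\cdot)$ and
all norms on $X$ refer to $\sigma$.

Write a neck as $[-T,T]\times\R/2\pi\Z$ with $\sigma=\d t^2+\d\theta^2$. Choose
a smooth odd function $\alpha(t)$, with values in $[0,\pi/2)$ for $t\ge0$ and
vanishing near $\pm T$, such that
$$\cos\alpha=e^{-|t|}+e^{|t|-T}\qquad\text{for }1\le|t|\le T-1.$$
On the remaining intervals we take $\cos\alpha\ge c$, with the derivatives of
$\alpha$ bounded independently of $T$. Put
$$\eta=\cos\alpha,\qquad\w(t)=\exp\Bigl(-\int_{|t|}^T\sin\alpha\Bigr),$$
and extend both functions by $1$ outside the necks. They are at most $1$, the
derivatives of their logarithms are bounded, and the integral of $\eta^2$ over
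$(X,\sigma)$ is at most $Cg$. The map
\begin{equation}
\label{neck}
(t,\theta)\mapsto\Bigl(\w\cos\theta,\ \w\sin\theta,\ \int_0^t\w\eta\Bigr)
\end{equation}
induces the metric $\w^2\sigma$. Its image lies in the solid unit cylinder, has
bounded height, and is round near its ends. It looks like two close discs
joined by a tiny catenoid.

For an immersion $u$ we denote by $I_u$ the induced metric and by $\nu_u$ the
unit normal.

\begin{df}
Let $M\ge2$. A smooth map $u:X\to\R^3$ is {\it $(M,k)$-tame} if
\begin{equation}
\label{chord}
|u(x)-u(x')|\ge M^{-1}\w(x)\min\bigl(d(x,x'),\eta(x)\bigr)
\quad\text{for all }x,x'\in X,
\end{equation}
and $|\nabla^ju|\le M\w$, $|\nabla^j\nu_u|\le M\eta$ for $1\le j\le k$.
\end{df}

A tame map is an embedding, with $M^{-2}\w^2\sigma\le I_u\le M^2\w^2\sigma$.
The integral of $|A|^2$ is the Dirichlet energy of $\nu_u$ in the metric $I_u$,
so
\begin{equation}
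\label{tameenergy}
W(u)\le M^C\int_X\eta^2\le M^Cg.
\end{equation}

\begin{prop}
\label{model}
There is a $(g^C,k)$-tame map $f$ with $I_f=\w^2\sigma$ on the necks.
\end{prop}
\begin{proof}
Remove the necks, and prolong each of the remaining half-collars to a cylinder
$y\ge2/3$, using the coordinate $i\pi/l-z$ at the upper ends. Interpolate the
hyperbolic metric on $2/3\le y\le1$ to the cusp metric $|\d z|^2/y^2$. This
gives a complete, possibly disconnected surface $Y$, whose curvature is
$-1+O(\e_0^2)$ in each $C^j$ norm. By the Ahlfors-Schwarz lemma and interior
elliptic estimates, its metric is $O(\e_0^2)$-close in each $C^j$ norm to the
conformally equivalent hyperbolic metric $Y_0$. The surface $Y_0$ has no closed
geodesic shorter than $\e_0/2$, since this would avoid the cusps and give a
further geodesic of $X$ shorter than $\e_0$.

Let $Z$ be a hyperbolic surface homeomorphic to $Y$, glued from pairs of pants
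whose boundaries are cusps or geodesics of length one. By fact \ref{diameter}
the corresponding components of $Y_0$ and $Z$ are at Teichm\"uller distance at
most $C\ln g$. Divide this distance into $C\ln g$ small steps. The Douady-Earle
extension \cite{de} is conformally natural and depends continuously, with its
derivatives, on the boundary map. So each step is realized by a diffeomorphism
whose lift is, on every ball of radius $10$, as $C^{k+1}$-close as we wish to
an isometry of the hyperbolic plane. We regard the identity $Y\to Y_0$ as one
more such step.

In a cusp the lift commutes with $z\mapsto z+1$. The nearby isometry almost
commutes with it, and hence is close to a translation $z\mapsto z+b$ with $b$
real. Using a cutoff on $1\le y\le2$ we make the map equal to this translation
for $y\ge2$. The result is a proper local diffeomorphism of degree one, so it
is still a diffeomorphism. Composing the steps we get $F:Y\to Z$ which is a
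translation on each set $y\ge2$, and such that the derivatives of $F^{\pm1}$ up
to order $k+1$ are at most $g^C$.

The pairs of pants of $Z$, joined along their geodesics and along the necks,
are the vertices of a trivalent graph with $3g-3$ edges. Embed this graph, with
total length at most $g^C$, in the edges of a cubical lattice of large constant
mesh. Smooth the boundary of its unit neighborhood in a standard way at the
corners and junctions. In each tube corresponding to a neck, replace a straight
section by the surface (\ref{neck}). Map $Z\setminus\{y>3\}$ onto the rest,
pants to pants, by standard maps which stretch along the tubes and twist them
by at most one turn. We choose the twists and the maps near $y=3$ so that the
composition with $F$ smoothly continues (\ref{neck}). This defines $f$.

Within bounded distance of the complement of the necks $\w$ and $\eta$ are
comparable to one, and tameness follows from the bounds on $F^{\pm1}$. On a
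neck the normal is $\pm(\eta\cos\theta,\eta\sin\theta,-\sin\alpha)$, which
gives the bounds on the derivatives. Two points of a neck with $|t-t'|\le1$
have images at distance at least $c\,\w\,d(x,x')$, while for $|t-t'|\ge1$ their
heights differ by at least $c\,\w\eta$. This gives (\ref{chord}).
\end{proof}

\section{Corrugations}
It remains to correct the conformal structure of $f$. Choose a radius $r_0$
much smaller than the lower bound for the injectivity radius of $\sigma$, and a
maximal $r_0$-separated set. On the discs of radius $10r_0$ about its points
take holomorphic coordinates with uniform bounds. Take cutoff functions
$\chi_j$, with bounded derivatives and supported in the discs of radius $2r_0$,
such that $\sum\chi_j^2=1$. The charts can be divided into $n_0$ families of
disjoint ones, where $n_0$ depends neither on $k$ nor on $\e_0$. We put
$n=3n_0$ and $k=2n+3$.

For a tensor $b$ let $\|b\|_s$ be the supremum over $x$ of $\eta(x)^{-2}$ times
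the $C^s$ norm of $b$ on the disc of radius $r_0$ about $x$. For fractional $s$
this is a H\"older norm.

The next lemma is Kuiper's corrugation \cite{kuiper}, written as in \cite{cds}.
We use a profile which is a graph, so that embeddings stay embedded however
much they are stretched.

\begin{lm}
\label{step}
Let $2\le j\le k-2$, and let $u$ be $(M,j+2)$-tame. On one family of disjoint
charts let $\varphi$ be the real part of the coordinate multiplied by a unit
complex number. Let $a$ be a smooth function supported in the corresponding
discs of radius $2r_0$, with $|\nabla^ia|\le M\w\eta$ for $0\le i\le j+2$. Then
for $\lambda\ge M^C$ there is a $(\lambda^C,j)$-tame map $u'$ with
$$\|\w^{-2}(I_{u'}-I_u-a^2\d\varphi^2)\|_{1/2}\le M^C\lambda^{-1/2}.$$
For fixed $\lambda$, the map $u'\in C^j$ depends continuously on
$u,a\in C^{j+2}$.
\end{lm}
\begin{proof}
For $s\in\R$ choose $b(s)$, of the sign of $s$, so that one period of the graph
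of $b(s)\sin x$ has length $2\pi\sqrt{1+s^2}$. Parametrize this graph from the
origin, with constant speed $\sqrt{1+s^2}$, as
$\theta\mapsto(\theta+\Gamma_1(s,\theta),\Gamma_2(s,\theta))$. The functions
$\Gamma_i$ are smooth and $2\pi$-periodic in $\theta$, and their derivatives
grow at most polynomially in $s$. Both vanish at $s=0$, and $\Gamma_1$ is even
in $s$, so it vanishes to second order.

Let $\xi$ be the gradient of $\varphi$ for $I_u$, and let $|\xi|$ be its norm
in that metric. Put $\tau=\d u(\xi)/|\xi|$ and $s=a|\xi|$, and define
$$u'=u+\frac1{\lambda|\xi|}
\bigl(\Gamma_1(s,\lambda\varphi)\,\tau+\Gamma_2(s,\lambda\varphi)\,\nu_u\bigr).$$
In this proof $O(\cdot)$ hides factors $M^C$. We have $1/|\xi|=O(\w)$ and
$s=O(\eta)$, and the same for their derivatives. Thus
$$\d u'=\d u+|\xi|^{-1}(\p_\theta\Gamma_1\,\tau+\p_\theta\Gamma_2\,\nu_u)\,
\d\varphi+\lambda^{-1}\mathcal E.$$
The normal part of $\mathcal E$ is $O(\w\eta)$. Its tangential part is
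$O(\w\eta^2)$, because $\Gamma_1=O(\eta^2)$ and
$\Gamma_2\nabla\nu_u=O(\eta^2)$. Each further derivative costs a factor
$O(\lambda)$. Since $\langle\d u,\tau\rangle=\d\varphi/|\xi|$ and
$(1+\p_\theta\Gamma_1)^2+(\p_\theta\Gamma_2)^2=1+s^2$, the first two terms
induce exactly the metric $I_u+a^2\d\varphi^2$. The error is therefore
$O(\w^2\eta^2/\lambda)$, and its first derivative is $O(\w^2\eta^2)$.
Interpolation gives the stated bound.

We check (\ref{chord}). If $d(x,x')\ge\lambda^{-1/2}$, then $|u(x)-u(x')|$ is
at least $M^{-1}\lambda^{-1/2}$ times the value of $\w\eta$ at either point. As
$u'-u=O(\w\eta/\lambda)$, we get $|u'(x)-u'(x')|\ge|u(x)-u(x')|/2$. If
$d(x,x')\le\lambda^{-1/2}$, replace $u$ by its linearization at $x$ in the
chart, and freeze $|\xi|$, $s$, $\tau$ and $\nu_u$ at $x$. Between $x$ and $x'$
this changes $\d u'$ by $O(\w\lambda^{-1/2})$. The frozen map is an affine map
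onto the tangent plane, followed by our parametrization of the cylinder over a
sine curve. It takes $x$ and $x'$ to points at distance at least
$M^{-C}\w\,d(x,x')$, and so does $u'$ if $\lambda$ is a large enough power of
$M$.

Finally, $\w^{-1}(\d u'-\d u)$ and its derivatives up to order $j$ are
$O(\lambda^C\eta)$. By the lower bound just proved for $\d u'$, the same holds
for $\nu_{u'}-\nu_u$. This gives the remaining conditions of tameness.
\end{proof}

We describe the conformal class of a metric $I$ by the traceless symmetric
tensor $[I]=2I/\operatorname{tr}_\sigma I-\sigma$. Let $\mathcal B$ be the set
of smooth traceless symmetric tensors $q$ with $\|q\|_k\le c_1$, with the $C^k$
topology, where $c_1$ is a small constant.

\begin{prop}
\label{approx}
For every constant $c_2>0$ there are $(g^C,2)$-tame maps $f_q$, depending
continuously in $C^2$ on $q\in\mathcal B$, such that
$\|[I_{f_q}]-q\|_{1/2}\le c_2$.
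\end{prop}
\begin{proof}
Let $f$ be the map of proposition \ref{model}. We aim at the metric
$J_q=\w^2(1+L\eta^2)(\sigma+q)$, for which $[J_q]=q$. We have
$$J_q-I_f=L\w^2\eta^2\Bigl(\sigma+q+\frac q{L\eta^2}
+\frac{\w^2\sigma-I_f}{L\w^2\eta^2}\Bigr).$$
The last fraction vanishes on the necks, and elsewhere $\w=\eta=1$. So if $L$
is a large power of $g$, the tensor in parentheses is $C^{k-1}$-close to
$\sigma$. In each chart it is then a combination of three forms $\d\varphi^2$,
given by the cube roots of unity, with coefficients which are bounded in
$C^{k-1}$ and are at least $c$. Multiplying by $\chi_j^2$ and grouping the
charts into families, we get
$$J_q-I_f=\sum_{i=1}^na_i^2\,\d\varphi_i^2,$$
where the $a_i$ and their derivatives up to order $k-1$ are at most
$g^C\w\eta$.

Apply lemma \ref{step} $n$ times, with $j=2n,2n-2,\dots,2$. At each step take
for $\lambda$ a power of $g$, independent of $q$, so large that the error is
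less than a prescribed constant. Since $n$ is an absolute constant, the final
map $f_q$ is $(g^C,2)$-tame. The norm $\|\w^{-2}(I_{f_q}-J_q)\|_{1/2}$ is as
small as we wish, and dividing by $1+L\eta^2$ gives the required bound.
\end{proof}

Now we remove the error. Garsia does this by applying Brouwer's theorem in
Teichm\"uller space. We use instead an argument which is local on $X$, so that
its constants depend neither on the genus nor on the lengths of the necks.

\begin{thm}
\label{exact}
If $c_2$ is a small enough constant, then for some $q\in\mathcal B$ the surface
$f_q(X)$ is conformally equivalent to $X$.
\end{thm}
\begin{proof}
For a vector field $v$ with $\|v\|_{3/2}$ small, $\psi_v(x)=\exp_xv(x)$ is a
$C^1$ diffeomorphism of $X$, and
$$[\psi_v^*\sigma]=\mathcal Lv+\mathcal Q(v).$$
Here $\mathcal Lv$ is the traceless part of the Lie derivative of $\sigma$,
which in a chart is $\bar\p v$ up to a smooth nonvanishing factor. The
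remainder $\mathcal Q$ is a smooth pointwise function of $(v,\nabla v)$
vanishing to second order at zero. Since $\eta\le1$,
$$\|\mathcal Q(v)-\mathcal Q(v')\|_{1/2}
\le C\bigl(\|v\|_{3/2}+\|v'\|_{3/2}\bigr)\|v-v'\|_{3/2}.$$

Given a traceless tensor $b\in C^{1/2}$, solve $\mathcal Lv_j=\chi_j^2b$ in
each chart by the Cauchy transform. Put $\mathcal Pb=\sum\tilde\chi_jv_j$,
where $\tilde\chi_j$ is a cutoff supported in the chart and equal to one on the
disc of radius $4r_0$. The field $v_j$ is holomorphic where $\tilde\chi_j$ is
not constant. Thus $\mathcal{LP}b=b+\mathcal Sb$, where $\mathcal S$ is a
continuous operator from $C^{1/2}$ to $C^\infty$. The charts have bounded
overlap, and $\eta$ changes by a bounded factor on each of them, so
$$\|\mathcal Pb\|_{3/2}+\|\mathcal Sb\|_k\le C\|b\|_{1/2}.$$

We look for $v=\mathcal Pb$ and $q=\mathcal Sb$ with
$[\psi_v^*\sigma]=[I_{f_q}]$. This equation reads
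$$b=\bigl([I_{f_{\mathcal Sb}}]-\mathcal Sb\bigr)-\mathcal Q(\mathcal Pb).$$
Consider it on the ball $\|b\|_{1/2}\le2c_2$. If $c_2$ is small, then
$\mathcal Sb\in\mathcal B$, and the last term is a contraction with values of
norm at most $c_2$. The term in parentheses is continuous and compact, because
$\mathcal S$ is smoothing, and it has norm at most $c_2$ by proposition
\ref{approx}. By Krasnoselskii's fixed point theorem for the sum of a compact
map and a contraction, there is a solution. For it $\psi_v$ is a conformal
$C^1$ diffeomorphism from $(X,I_{f_q})$ to $(X,\sigma)$. Both metrics are
smooth, so $\psi_v$ is smooth, and $f_q\circ\psi_v^{-1}$ is a smooth conformal
embedding of $X$.
\end{proof}

\section{Conclusion}
We can now put the estimates together.

\begin{thm}
\label{main}
There is an absolute constant $C$ such that every closed Riemann surface of
genus $g\ge2$ has a smooth conformal embedding in $\R^3$ of Willmore energy at
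most $g^C$. With Weil-Petersson probability tending to one as $g\to\infty$,
every smooth conformal embedding of $X\in\M_g$ in $\R^3$ has Willmore energy at
least $g^{11/10}$.
\end{thm}
\begin{proof}
The first statement follows from theorem \ref{exact}, proposition \ref{approx}
and (\ref{tameenergy}).

For the second, let $g$ be large, and suppose that $X$ is expanding and has a
conformal embedding with $W<g^{11/10}$. Then (\ref{hyp}) holds by
(\ref{total}). By theorems \ref{fewspines} and \ref{onegraph} all such $X$ lie
in a subset of $\M_g$ of volume at most
$$C^gg^{26g/25}\bigl(g^{3/20+o(1)}\bigr)^{6g-6}=g^{(97/50+o(1))g}.$$
By fact \ref{volume} this subset has probability at most
$g^{-(3/50-o(1))g}$. By fact \ref{expanding} the probability that $X$ is not
expanding also tends to zero.
\end{proof}

Comparing with the branched covering of the sphere described in the
introduction, we get the following

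\begin{cor}
With probability tending to one as $g\to\infty$, the number $w(X)$ exceeds the
infimum of $W$ over the branched conformal immersions of $X$ in $\R^3$ by a
factor of at least $cg^{1/10}$. For such $X$ this infimum is not attained by a
smooth embedding, and no minimizing sequence consists of smooth embeddings.
\end{cor}

Finally, the number $w_g=\sup_{X\in\M_g}w(X)$ is finite for every $g\ge2$, and
$$\frac{11}{10}\le\liminf_{g\to\infty}\frac{\ln w_g}{\ln g}
\le\limsup_{g\to\infty}\frac{\ln w_g}{\ln g}<\infty.$$
We have not tried to optimize either exponent, and we do not know whether the
limit exists.

\end{document}
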